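\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent \textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Lip}{\operatorname{Lip}}
\begin{document}

\title{Quadratic BSDE systems with path-dependent data: the optimal a priori estimate is not primitive recursive}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the size of the a priori estimate for systems of quadratic BSDEs whose terminal value is a bounded Lipschitz functional of the Brownian path. Under the structure condition of Bensoussan and Frehse and an a priori bound on the value process, the control process is bounded by a function of the Lipschitz constant lying in a finite level of the Ackermann hierarchy. The level depends on the size of the terminal value. Our main result is that every level occurs, already for the simplest two-player game with quadratic costs. The best estimate is therefore finite but not primitive recursive. Uniqueness has a threshold on the same scale. In particular, the game can have a continuum of solutions for a bounded terminal functional whose Lipschitz constant on the ball of radius $\rho$ grows more slowly than every iterate of $\log\rho$.
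\end{abstract}

\textbf{MSC-classification}: 60H10, 60H30, 91A15.

\section{Introduction}
A backward stochastic differential equation (BSDE) with path-dependent data reads
\begin{equation}\label{bsde}
Y_t=F(W)+\int_t^1f(s,W,Y_s,Z_s)ds-\int_t^1Z_sdW_s,\quad t\in[0,1].
\end{equation}
Here $W$ is a $d$-dimensional Brownian motion, the terminal functional $F$ and the generator $f$ take values in $\R^n$, and the unknowns are the value process $Y$ and the control process $Z$. Pardoux and Peng \cite{PP} solved \eqref{bsde} for Lipschitz generators. Kobylanski \cite{Ko} treated $n=1$ with quadratic growth in $z$. Peng \cite{P} posed the quadratic case with $n>1$ as an open problem, and Frei and dos Reis \cite{FR} showed that it cannot be solved without further assumptions.

Three kinds of assumptions have been used. Tevzadze \cite{T} and Harter and Richou \cite{HR} impose smallness. Cheridito and Nam \cite{CN} and Xing and \v{Z}itkovi\'{c} \cite{XZ} obtain results for Markovian data. The theory in \cite{XZ} covers fully coupled generators with the structure found by Bensoussan and Frehse \cite{BF}, and it rests on an a priori H\"{o}lder estimate. The third approach allows large non-Markovian data and restricts the coupling. It includes the diagonal generators of Hu and Tang \cite{HT}, the triangular generators of Luo \cite{L} and of Jackson and \v{Z}itkovi\'{c} \cite{JZ}, and the classes studied by Nam \cite{N}, Jackson \cite{J} and Fan, Hu and Tang \cite{FHT,FHT1}. For a particular two-player system, Wang \cite{Wa} recently obtained existence and generic uniqueness, together with bounded terminal values having two solutions.

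Several of these works start, as Briand and Elie \cite{BE} do in the scalar case, from a bound on $Z$ for regular terminal values. The bound comes from the linearized equation, which is tractable for triangular generators and ill posed in general \cite{JZ,J}. A basic question thus lies behind the passage from \cite{XZ} to \cite{L,JZ}: what becomes of the a priori estimate when the generator is fully coupled and the data depend on the whole path?

We show that the estimate has the size of the Ackermann function. Consider the generator
\begin{equation}\label{game}
f^1(z)=\tfrac12(z^{11})^2+z^{12}z^{22},\qquad f^2(z)=\tfrac12(z^{22})^2+z^{21}z^{11},
\end{equation}
with $n=d=2$. It belongs to the game in which player $i$ chooses the drift $a^i$ of $W^i$ and maximizes the expectation of $F^i(W)-\frac12\int_0^1|a^i_t|^2dt$. The equilibrium actions are $a^i=Z^{ii}$. Let $\mathcal{Z}(m)$ be the supremum of $\|Z^{11}\|_\infty$ over all $m$-Lipschitz functionals $F$ with $|F|\le m$, and let $A$ be the Ackermann function. We prove that, for a constant $c$ and all large $m$,
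\begin{equation}\label{main}
A\big(\lfloor\log_2\log_2m-c\rfloor\big)\le\mathcal{Z}(m)\le A\big(\lceil\exp\exp(cm^2)\rceil\big).
\end{equation}
So $\mathcal{Z}(m)$ is finite, but it eventually exceeds every primitive recursive function of $m$, for instance a tower of $m$ exponentials. The same holds for the sensitivity of $Y_0$ to uniform perturbations of $F$. No H\"{o}lder estimate with primitive recursive constants extends to path-dependent data. This accounts for the restrictions on the coupling in the works above, since any argument that yields a primitive recursive bound must exclude \eqref{game}.

The size of the estimate also decides uniqueness. Let $F$ be bounded and Lipschitz on balls. We prove that \eqref{bsde} is well posed if the Lipschitz constants grow like the inverse of a sufficiently high level of the Ackermann hierarchy. Conversely, for every fixed level there is such an $F$ for which the game has a continuum of solutions.

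The lower bounds are the main contribution. In \eqref{game}, a small change in the reward of one player causes a large change in the value of the other. We nest this amplification in itself, and each nesting costs only a bounded enlargement of the rewards. The matching upper bound holds for all generators with the structure of \cite{BF}. Its proof uses the Lyapunov function of \cite{BF,XZ} and a small-BMO estimate in the manner of \cite{T}. In place of hole filling it uses a pigeonhole argument over time scales. That argument is borrowed from the energy increment method of Szemer\'{e}di's regularity lemma, see Tao \cite{Ta}, and Gowers' lower bound \cite{G} suggested that it might be sharp.

Section 2 contains the setting, all main statements and the proofs of the upper bounds. Section 3 constructs the terminal functionals that give the lower bounds.

\section{Preliminaries and main results}
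We work on the space $\Omega$ of continuous paths $w:[0,1]\to\R^d$ with $w(0)=0$. It carries the Wiener measure $P$, the coordinate process $W$ and its augmented filtration $(\mathcal{F}_t)$. Other horizons reduce to $1$ by Brownian scaling. We write $E_t=E[\,\cdot\,|\mathcal{F}_t]$, $\|w\|_t=\sup_{s\le t}|w(s)|$, $\|w\|=\|w\|_1$ and
\begin{equation*}
W^{t,w}_s=w(s\wedge t)+W_{s\vee t}-W_t.
\end{equation*}
Lipschitz constants on $\Omega$ refer to $\|\cdot\|$. A matrix $z\in\R^{n\times d}$ has rows $z^i$ and entries $z^{ij}$. In a solution of \eqref{bsde}, $Y$ is continuous and adapted, and $Z$ is predictable with $\int_0^1|Z_s|^2ds<\infty$ a.s. Two spaces are needed:
\begin{itemize}
\item $\cS^\infty$, the bounded continuous adapted processes;
\item $BMO$, the integrals $Z\cdot W$ for which $E_\tau\int_\tau^1|Z_s|^2ds$ is bounded uniformly over stopping times $\tau$.
\end{itemize}
The Ackermann hierarchy is defined on the positive integers by
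\begin{equation*}
A_0(m)=2m,\qquad A_{j+1}(m)=A_j^{(m)}(1),\qquad A(m)=A_m(m),
\end{equation*}
where $A_j^{(m)}$ is the $m$-fold iterate. Thus $A_1(m)=2^m$, and $A_2(m)$ is a tower of $m$ twos. Every primitive recursive function is eventually dominated by some $A_j$; see \cite{GRS} for this hierarchy. The numbers $A_j(m)$ increase with $m$, are nondecreasing in $j$, and satisfy $A_j(m+1)\ge2A_j(m)$ for $j\ge1$. We shall use two consequences:
\begin{align}
&A_{j+1}(k)\ge K^kA_j(K^k)&&\text{for }j\ge1,\ K\in\mathbb{N}\text{ and all large }k,\label{ack1}\\
&A_j^{(m^3)}(m)\le A_{j+2}(m)&&\text{for }j\ge0,\ m\ge5.\label{ack2}
\end{align}
Both follow from $A_{j+1}(k)=A_j(A_{j+1}(k-1))\ge A_j(A_2(k-1))$ for $j\geq1$. For \eqref{ack2}, note also that $A_j^{(m^3)}(m)\le A_{j+1}(m^3+m)$ and $m^3+m\le A_2(m-1)$.

A shift $\eta$ of the increments on $[r,r']$ satisfies $\|\eta\|\le\sqrt{r'-r}\,\|\dot\eta\|_{L^2}$. Hence the Gaussian Poincar\'{e} inequality (see \cite[Section 5.5]{Bo}) takes the following form.
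\begin{lemma}\label{poincare}
If $\Phi:\Omega\to\R$ is $L$-Lipschitz, $w\in\Omega$ and $t\le r\le r'$, then
\begin{equation*}
E_r\big|E_{r'}\Phi(W^{t,w})-E_r\Phi(W^{t,w})\big|^2\le L^2(r'-r).
\end{equation*}
\end{lemma}
For a smooth $h:\R^n\to\R$, put
\begin{equation*}
\cL h(x,z,b)=\frac12\sum_{i,j}\partial_{ij}h(x)\,z^i\cdot z^j-Dh(x)\cdot b.
\end{equation*}
The next construction is due to Bensoussan and Frehse \cite{BF}, see also \cite{XZ}. We include a proof because we need the size of the constants.
\begin{lemma}\label{lyap}
For $C,R>0$ there is a smooth $h$ with $h(0)=0$ and $h(x)\ge|x|^2$ such that $\cL h(x,z,b)\ge|z|^2$ whenever $|x|\le R$ and
\begin{equation}\label{bf}
|b^i|\le C\Big(|z^i||z|+\sum_{j<i}|z^j|^2\Big),\quad i=1,\ldots,n.
\end{equation}
\end{lemma}
\begin{proof}
By downward induction on $k$ we find, for every $C$, a constant $c_k$ and a smooth function $h_k(x)\ge\sum_{i\ge k}x_i^2$ with $h_k(0)=0$ such that
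\begin{equation*}
\cL h_k\ge\sum_{i\ge k}|z^i|^2-c_k\sum_{i<k}|z^i|^2
\end{equation*}
under \eqref{bf} and $|x|\le R$. Start with $h_{n+1}=0$ and $c_{n+1}=0$. Let $g$ and $c$ be the function and the constant for $k+1$ and $2C$. If $l\in\R^d$ and $|l|\le C|z|$, then $b+zl$ satisfies \eqref{bf} with $2C$. Minimizing over $l$ gives
\begin{equation*}
\cL g(x,z,b)-C|Dg\,z||z|\ge\sum_{i>k}|z^i|^2-c\sum_{i\le k}|z^i|^2.
\end{equation*}
Set $a=1+C^2/2$, $\gamma=a(1+c)$, $\phi=\gamma x_k^2+ag$ and $h_k=e^\phi-1$. Then
\begin{equation*}
e^{-\phi}\cL h_k=\tfrac12|D\phi\,z|^2+\gamma|z^k|^2-2\gamma x_kb^k+a\cL g.
\end{equation*}
Since $2\gamma x_kz^k=D\phi\,z-aDg\,z$, we have
\begin{equation*}
|2\gamma x_kb^k|\le\tfrac12|D\phi\,z|^2+\tfrac12C^2|z|^2+aC|Dg\,z||z|+2\gamma RC\sum_{i<k}|z^i|^2.
\end{equation*}
Therefore
\begin{equation*}
e^{-\phi}\cL h_k\ge\sum_{i\ge k}|z^i|^2-\big(ac+\tfrac12C^2+2\gamma RC\big)\sum_{i<k}|z^i|^2.
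\end{equation*}
As $e^\phi$ is at least $1$ and is bounded on the ball, the induction is complete. Take $h=h_1$.
\end{proof}

The generator is a Borel function $f:[0,1]\times\Omega\times\R^n\times\R^{n\times d}\to\R^n$. For constants $C\ge1$ and $\alpha\in[0,1)$, it is subject to the conditions below.
\begin{itemize}
\item[(A1)] For all values of the arguments,
\begin{align*}
|f(t,w,y,z)-f(t,\bar w,\bar y,\bar z)|&\le C(1+|z|^2+|\bar z|^2)\big(\|w-\bar w\|_t+|y-\bar y|\big)\\
&\quad+C(1+|z|+|\bar z|)|z-\bar z|.
\end{align*}
\item[(A2)] For $i=1,\ldots,n$,
\begin{equation*}
|f^i(t,w,y,z)|\le C\Big(1+|z|^{1+\alpha}+|z^i||z|+\sum_{j<i}|z^j|^2\Big).
\end{equation*}
\item[(A3)] For every $r>0$ there is $R\ge1$ with the following property. Every solution on an interval $[t,1]$ with $Y$ and $Z$ bounded and $|Y_1|\le r$ satisfies $|Y|\le R$.
\end{itemize}
\begin{remark}
Condition (A2) is the structure condition of \cite{BF,XZ}. It allows triangular quadratic terms as in \cite{L}, and also products of $z^i$ with all other rows. The generator \eqref{game} satisfies (A1) and (A2). It has the form $f^i=z^i\cdot l^i(z)$ with $l^i$ linear, so Girsanov's theorem gives $\|Y^i\|_\infty\le\|Y^i_1\|_\infty$ when $Z$ is bounded. Thus (A3) holds with $R=\max\{1,\sqrt2\,r\}$.
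\end{remark}
\begin{lemma}\label{energy}
Assume (A1) and (A2), and let $R\ge1$. There is $K=K(n,C,\alpha,R)\geq1$ such that $|f|\le K(1+|z|^2)$ and every solution with $|Y|\le R$ has the following properties.
\begin{itemize}
\item[(i)] For stopping times $\sigma\le\tau$ and $\mathcal{F}_\sigma$-measurable $c$ with $|c|\le R$,
\begin{equation*}
E_\sigma\int_\sigma^\tau|Z_s|^2ds\le KE_\sigma\big[|Y_\tau-c|^2+\tau-\sigma\big].
\end{equation*}
In particular, $Z\cdot W\in BMO$.
\item[(ii)] If $(\bar Y,\bar Z)$ is a solution for another terminal value, with $|\bar Y|\le R$ and $|\bar Z|\le B$, then
\begin{equation*}
\sup_tE|Y_t-\bar Y_t|^2+E\int_0^1|Z_s-\bar Z_s|^2ds\le Ke^{K(1+B^2)}E|Y_1-\bar Y_1|^2.
\end{equation*}
\end{itemize}
\end{lemma}
\begin{proof}
Let $h$ be twice the function of Lemma \ref{lyap} for the radius $2R$. By (A2), $f$ is the sum of a vector satisfying \eqref{bf} and a term of order $1+|z|^{1+\alpha}$. Young's inequality gives a constant $K_0$ such that, for $|x|\le2R$,
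\begin{equation}\label{hprop}
\begin{aligned}
&|x|^2\le h(x)\le K_0|x|^2,&&|Dh(x)|\le K_0|x|,\\
&\cL h(x,z,0)\ge|z|^2,&&\cL h(x,z,f(t,w,y,z))\ge|z|^2-K_0.
\end{aligned}
\end{equation}
It\^{o}'s formula for $h(Y-c)$ and localization prove (i).

For (ii), put $x=Y-\bar Y$, $\zeta=Z-\bar Z$ and $b=f(Y,Z)-f(\bar Y,\bar Z)$, omitting $(t,W)$. We claim that
\begin{equation}\label{ws}
\cL h(x,\zeta,b)\ge\tfrac12|\zeta|^2-K(1+B^2)|x|^2.
\end{equation}
Suppose that $|x|\le1/(4CK_0)$. By (A1),
\begin{equation*}
|b|\le C(1+2B+|\zeta|)|\zeta|+C(1+2B^2)|x|,
\end{equation*}
and \eqref{ws} follows from the second and third bounds in \eqref{hprop}. Suppose that $|x|>1/(4CK_0)$. By (A1) and (A2),
\begin{equation*}
|b-f(Y,\zeta)|\le K(1+B)(1+B+|\zeta|).
\end{equation*}
The last bound in \eqref{hprop} gives $\cL h\ge\frac12|\zeta|^2-K(1+B^2)$ for a larger $K$. This implies \eqref{ws} because $|x|$ is bounded below. Now apply It\^{o}'s formula to $h(Y-\bar Y)$ and use Gronwall's lemma.
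\end{proof}

We begin with the upper bound.
\begin{theorem}\label{upper}
Assume (A1)--(A3). For every $r>0$ there is an integer $j\ge1$, depending only on $n$, $C$, $\alpha$ and the constant $R$ in (A3), with the following property. If $|F|\le r$ and $F$ is $m$-Lipschitz for an integer $m\ge j$, then BSDE \eqref{bsde} has a unique solution with $Y\in\cS^\infty$, and
\begin{equation*}
|Z^i|\le A_j(m),\quad i=1,\ldots,n.
\end{equation*}
Moreover, $Y_t=u(t,W)$, where $u(t,w)$ is the initial value of the solution on $[t,1]$ with $W$ replaced by $W^{t,w}$ in $F$ and $f$.
\end{theorem}
\begin{proof}
We proceed in four steps.

\emph{Step 1.} Fix $B>0$ and put $\hat f(t,w,y,z)=f(t,w,y,\min\{1,B/|z|\}z)$. This generator is bounded and Lipschitz. It satisfies (A1) and (A2) with the same constants as $f$. Let $(Y^{t,w},Z^{t,w})$ solve the BSDE on $[t,1]$ with data $F(W^{t,w})$ and $\hat f(s,W^{t,w},\cdot,\cdot)$. Define
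\begin{equation*}
u(t,w)=Y_t^{t,w},\qquad M(t)=\max\Big\{1,\ \sup_{s\ge t}\Lip u(s,\cdot)\Big\}.
\end{equation*}
Uniqueness and the usual $L^2$ estimate for Lipschitz BSDEs \cite{PP,Z} show that $u$ is deterministic, that $Y_s^{t,w}=u(s,W^{t,w})$, and that
\begin{equation}\label{crude}
M(t)\le e^{\gamma(s-t)}M(s),\quad t\le s,
\end{equation}
with a constant $\gamma$ depending on $B$.

Write $Z=Z^{t,w}$. For $t\le a<b\le1$, Lemma \ref{poincare} applied to $u^i(b,\cdot)$ gives
\begin{equation*}
\Big(E_a\int_a^b|Z^i_s|^2ds\Big)^{1/2}\le M(t)\sqrt{b-a}+2\|\hat f\|_\infty(b-a).
\end{equation*}
Square this and sum over partitions of $[a,b]$ whose mesh tends to zero. The result is $E_a\int_a^b|Z^i_s|^2ds\le M(t)^2(b-a)$ for all $a<b$. Hence
\begin{equation}\label{zbound}
|Z^i|\le M(t)\quad\text{on }[t,1].
\end{equation}

\emph{Step 2.} Let $K$ be given by Lemma \ref{energy}, and put $K_1=1+K(R^2+1)$ and $\epsilon_0=1/(360C^2)$. Choose $\epsilon\in(0,\epsilon_0]$ and an integer $J\ge2$ such that
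\begin{equation}\label{choice}
2RK\Big(\sqrt{n\epsilon}+\frac{KK_1}{J-1}\Big)+K\epsilon\le\epsilon_0.
\end{equation}
Neither depends on $B$. In this step and the next, suppose that $|u(s,\cdot)|\le R$ for all $s\ge t_*$. Call $(t;t_1,\ldots,t_k)$ \emph{admissible} if $t_*\le t\le t_k\le\cdots\le t_1\le1$ and
\begin{equation*}
(t_{i+1}-t)M(t_i)^2\le\epsilon,\quad 1\le i<k.
\end{equation*}
We claim that
\begin{equation}\label{key}
M(t)\le2M(t_J)\quad\text{if }(t;t_1,\ldots,t_J)\text{ is admissible}.
\end{equation}

Let $t\le s\le a\le t_J$ and $(Y,Z)=(Y^{s,w},Z^{s,w})$. For $1\le i<J$, put
\begin{equation*}
d_i=E_a\int_{t_{i+1}}^{t_i}(1+|Z_v|^2)dv,\qquad c_i=E_aY_{t_i}.
\end{equation*}
Lemma \ref{energy}(i) with $c=0$ gives $\sum_id_i\le K_1$. The equation gives $E_a|Y_{t_{i+1}}-E_{t_{i+1}}Y_{t_i}|\le Kd_i$. Lemma \ref{poincare} and admissibility give $E_a|E_{t_{i+1}}Y_{t_i}-c_i|\le\sqrt{n\epsilon}$. Now use Lemma \ref{energy}(i) on $[a,t_{i+1}]$ with $c=c_i$. Since $|Y_{t_{i+1}}-c_i|\le2R$ and $t_J\le t_{i+1}\le a+\epsilon$, we obtain
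\begin{equation*}
E_a\int_a^{t_J}|Z_v|^2dv\le2RK\big(\sqrt{n\epsilon}+Kd_i\big)+K\epsilon.
\end{equation*}
Averaging over $i$ and using \eqref{choice}, we find
\begin{equation}\label{small}
E_a\int_a^{t_J}|Z_v|^2dv\le\epsilon_0.
\end{equation}

Take a second path $\bar w$ with solution $(\bar Y,\bar Z)=(Y^{s,\bar w},Z^{s,\bar w})$, and put $\delta=\|w-\bar w\|_s$ and $\beta=1+|Z|+|\bar Z|$. By \eqref{small},
\begin{equation*}
E_a\int_a^{t_J}\beta_v^2dv\le9\epsilon_0=:\mu^2.
\end{equation*}
Let $p$ and $q^2$ be the suprema over $a\in[s,t_J]$ of $\|Y_a-\bar Y_a\|_\infty$ and $\|E_a\int_a^{t_J}|Z_v-\bar Z_v|^2dv\|_\infty$. Both are finite. The generators differ by at most $C\beta^2(\delta+p)+C\beta|Z-\bar Z|$, and $|Y_{t_J}-\bar Y_{t_J}|\le M(t_J)\delta$. It\^{o}'s formula for $|Y-\bar Y|^2$ yields
\begin{align*}
p^2+q^2&\le2M(t_J)^2\delta^2+4C\mu^2p(\delta+p)+4C\mu pq\\
&\le\big(2M(t_J)^2+\tfrac1{20}\big)\delta^2+\tfrac14p^2+q^2,
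\end{align*}
where we used $4C\mu^2\le4C^2\mu^2=1/10$. Thus $p\le2M(t_J)\delta$. This bounds $\Lip u(s,\cdot)$ for every $s\in[t,t_J]$ and proves \eqref{key}.

\emph{Step 3.} We show by downward induction on $k=J,\ldots,1$ that
\begin{equation}\label{ind}
M(t)\le A_{2(J-k)}(m)
\end{equation}
whenever $(t;t_1,\ldots,t_k)$ is admissible and $m$ is an integer with $m\ge\max\{5,1/\epsilon,M(t_k)\}$. For $k=J$ this is \eqref{key}.

For $k<J$, divide $[t,t_k]$ into $m^3$ equal intervals. Each of them, say $[a,b]$, has length at most $\epsilon/m^2$. Therefore $(a;t_1,\ldots,t_k,b)$ is admissible. Apply the induction hypothesis to these intervals from right to left. It gives $M(t)\le A_{2(J-k-1)}^{(m^3)}(m)$, and \eqref{ack2} gives \eqref{ind}.

Take $k=1$ and $t_1=1$, and let $j$ be the least integer not below $\max\{2J,5,1/\epsilon\}$. We conclude that $M(t_*)\le A_j(m)$ whenever $F$ is $m$-Lipschitz and $m\ge j$.

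\emph{Step 4.} Choose $B=2\sqrt n\,A_j(m)$. Suppose that $M(t)\le2A_j(m)$. By \eqref{zbound}, the truncation is inactive on $[t,1]$. So (A3) gives $|u(s,W)|\le R$ a.s.\ for $s\ge t$. By continuity and the full support of $P$, we have $|u(s,w)|\le R$ for every $w$. Step 3 now improves the bound to $M(t)\le A_j(m)$. By \eqref{crude}, the weaker bound then holds at time $(t-\gamma^{-1}\log2)^+$.

Starting from $t=1$, we reach $M(0)\le A_j(m)$ after finitely many steps. The truncation is therefore never active, and all assertions except uniqueness follow. Uniqueness follows from Lemma \ref{energy}(ii), applied with a radius that bounds both solutions.
\end{proof}

The Lipschitz constant may be unbounded if it grows very slowly.
\begin{theorem}\label{slow}
Assume (A1)--(A3), and let $r$ and $j$ be as in Theorem \ref{upper}. Suppose that $|F|\le r$ and that, for infinitely many integers $m$, $F$ is $m$-Lipschitz on the ball $\{\|w\|\le A_{j+1}(m)\}$. Then BSDE \eqref{bsde} has a unique solution with $Y\in\cS^\infty$.
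\end{theorem}
\begin{proof}
For these $m$, compose $F$ with the radial retraction onto the ball, which is $2$-Lipschitz. For large $m$, the resulting functional $F_m$ has a solution $(Y^m,Z^m)$ with $|Y^m|\le R$ and $|Z^m|\le B_m:=\sqrt n\,A_j(2m)$. By \eqref{ack1} and the Gaussian tail of $\|W\|$,
\begin{equation*}
e^{K(1+B_m^2)}P\big(\|W\|>A_{j+1}(m)\big)\to0\quad\text{for every }K.
\end{equation*}
If $m'\ge m$, then $F_{m'}=F_m=F$ on the smaller ball. Lemma \ref{energy}(ii) shows that $(Y^m,Z^m)$ is Cauchy in $L^2(dt\otimes P)$. The generators converge in $L^1(dt\otimes P)$ by continuity and quadratic growth, so the limit solves \eqref{bsde}. The same lemma shows that $(Y^m,Z^m)$ converges to any solution with $Y\in\cS^\infty$.
\end{proof}

The next two theorems are our main results. They show that no fixed level of the hierarchy is enough, either in Theorem \ref{upper} or in Theorem \ref{slow}. Write $e_1=(1,0)$.
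\begin{theorem}\label{lower}
Let $f$ be given by \eqref{game}. For every $j\ge1$ there is $r>0$ such that the following hold for all large integers $m$.
\begin{itemize}
\item[(i)] There is an $m$-Lipschitz $F$ with $|F|\le r$ whose solution satisfies
\begin{equation*}
\|Z^{11}\|_\infty\ge A_j(m).
\end{equation*}
\item[(ii)] There are $m$-Lipschitz functionals $F^+$ and $F^-$ with $|F^\pm|\le r$ such that
\begin{equation*}
\sup_w|F^+(w)-F^-(w)|\le\frac1{A_j(m)},\qquad Y_0^+=e_1,\qquad Y_0^-=-e_1.
\end{equation*}
\end{itemize}
\end{theorem}
\begin{theorem}\label{nonunique}
Let $f$ be given by \eqref{game}. For every $j\ge1$ there is a bounded functional $F$ with the following properties.
\begin{itemize}
\item[(i)] For all large integers $m$, $F$ is $m$-Lipschitz on $\{\|w\|\le A_j(m)\}$.
\item[(ii)] For every $y\in\R^2$ with $|y|\le1$, BSDE \eqref{bsde} has a solution with $(Y,Z\cdot W)\in\cS^\infty\times BMO$ and $Y_0=y$.
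\end{itemize}
\end{theorem}
\begin{corollary}\label{cor}
The bounds \eqref{main} hold. In particular, $\mathcal{Z}$ is finite and eventually exceeds every primitive recursive function.
\end{corollary}
\begin{remark}
All these solutions are Nash equilibria among controls $a$ with $a\cdot W\in BMO$. Indeed, let player $3-i$ use $Z^{3-i,3-i}$ and let player $i$ use $a^i$. Under the corresponding Girsanov measure, the expected payoff of player $i$ is $Y_0^i-\frac12E\int_0^1|a^i_t-Z^{ii}_t|^2dt$. Theorem \ref{lower}(ii) thus says that the number of digits of the rewards needed to determine one digit of the equilibrium values is not primitive recursive. The case $j=2$ of Theorem \ref{nonunique} is the statement about iterated logarithms in the abstract.
\end{remark}

\section{A two-player game that attains every level}
Throughout this section, $f$ is given by \eqref{game}, and $c$ denotes absolute constants. For a bounded Lipschitz $F:\Omega\to\R^2$, let $\cE[F]=Y_0$, which is well defined by Theorem \ref{upper}. Clearly $\cE[F+y]=\cE[F]+y$ for $y\in\R^2$.

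Given times $0=t_0<t_1<\cdots<t_k\le1$, the \emph{pieces} of $w\in\Omega$ are the rescaled increments
\begin{equation*}
w^{(i)}(t)=\frac{w(t_{i-1}+t(t_i-t_{i-1}))-w(t_{i-1})}{\sqrt{t_i-t_{i-1}}},\quad t\in[0,1].
\end{equation*}
The map $w\mapsto w^{(i)}$ is linear with norm at most $2(t_i-t_{i-1})^{-1/2}$.
\begin{lemma}\label{compose}
Let $\Phi_0$ be a constant, and let $\Phi_i$ be a bounded Lipschitz function of $w^{(1)},\ldots,w^{(i)}$. Suppose that
\begin{equation*}
\cE\big[\Phi_i(w^{(1)},\ldots,w^{(i-1)},\cdot)\big]=\Phi_{i-1}(w^{(1)},\ldots,w^{(i-1)}),\quad i=1,\ldots,k.
\end{equation*}
Then the solution with terminal functional $\Phi_k$ satisfies $Y_{t_i}=\Phi_i$ for all $i$. In particular, $\cE[\Phi_k]=\Phi_0$.
\end{lemma}
\begin{proof}
Since $f(0)=0$, we have $Y_{t_k}=\Phi_k$. Suppose that $Y_{t_i}=\Phi_i$. By uniqueness, $Y$ agrees on $[0,t_i]$ with the solution for $\Phi_i$. By Theorem \ref{upper}, $Y_{t_{i-1}}$ is the initial value of the equation with the first $i-1$ pieces frozen. The generator is homogeneous of degree two, so that equation is invariant under Brownian scaling. Its initial value is therefore $\Phi_{i-1}$.
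\end{proof}

We need one explicit solution. Let $F=(\phi^1(W^1_1),\phi^2(W^1_1))$ with $\phi^1,\phi^2$ bounded and Lipschitz. Then It\^{o}'s formula shows that $Z^{12}=Z^{22}=0$ and
\begin{equation}\label{explicit}
Y^1_t=\log E_t\big[e^{\phi^1(W^1_1)}\big],\qquad Y^2_t=\frac{E_t\big[e^{\phi^1(W^1_1)}\phi^2(W^1_1)\big]}{E_t\big[e^{\phi^1(W^1_1)}\big]}.
\end{equation}
We then say that player 1 is active and player 2 is passive. The roles are exchanged if $F$ depends only on $W^2_1$.

We build solutions forward in time, writing the value as a sum $s+v$. The part $s$ depends tamely on the path, while the \emph{signal} $v$ may depend on it very steeply. The next lemma shrinks the signal at the price of a large tame term. It has a switch $\theta$. It also has a stopping indicator $\lambda$, which will prevent the tame terms from accumulating.
\begin{lemma}\label{lever}
For $\Lambda\ge0$ there is $p\in[e^{-(\Lambda+4)^2},1]$ with the following property. Let $\rho\ge1$ and $q=p\rho$. There are maps $\lambda(w)\in[0,1]$, $S(s,\theta,w)\in\R^2$ and $U(v,w)\in\R^2$, defined for $w\in\Omega$, $s\in\R^2$, $\theta\in[0,1]$ and $|v|\le\min\{q,q^3\}/12$, such that:
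\begin{itemize}
\item[(a)] $\cE[S(s,\theta,\cdot)+U(v,\cdot)]=s+v$ whenever $\theta=1$ or $v=0$.
\item[(b)] $U$ is Lipschitz and $|U|\le1$. It vanishes if $v=0$ or $\lambda(w)>0$. If $q\ge8$, then
\begin{equation*}
|U(v,w)-U(\bar v,\bar w)|\le q^{-1}|v-\bar v|+6\|w-\bar w\|.
\end{equation*}
\item[(c)] $S(s,0,w)=s$ and $|S|\le3|s|+3\rho$. If $\lambda(w)<1$, then $|S|\le(1-\theta)|s|+3\rho\theta$. Moreover,
\begin{equation*}
|S(s,\theta,w)-S(\bar s,\bar\theta,\bar w)|\le3|s-\bar s|+c(\rho+|\bar s|)\big(|\theta-\bar\theta|+\|w-\bar w\|\big).
\end{equation*}
\item[(d)] $\lambda$ is $4$-Lipschitz, and $\lambda(w)=1$ if $4\|w\|\le\Lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $X$ be a standard Gaussian variable and $\chi(x)=\max\{-1,\min\{x,1\}\}$. Define
\begin{align*}
&p=E\chi\big((|X|-\Lambda-2)^+\big),&&g(x)=p^{-1}\operatorname{sgn}(x)\chi\big((|x|-\Lambda-2)^+\big),\\
&\kappa(x)=\frac{(1-|x|)^+}{E(1-|X|)^+},&&\lambda_0(x)=\chi\big((\Lambda+2-|x|)^+\big).
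\end{align*}
Then $p\ge P(|X|\ge\Lambda+3)\ge e^{-(\Lambda+4)^2}$. The function $\kappa$ is bounded by $3$ and is $3$-Lipschitz. The function $g$ is bounded by $1/p$ and is $1/p$-Lipschitz. We have $g=0$ where $\lambda_0>0$, and $\kappa=0$ where $\lambda_0<1$. Also,
\begin{equation}\label{moments}
E\chi(X)=Eg(X)=0,\qquad E\kappa(X)=E[g(X)\chi(X)]=1,\qquad g\kappa=0.
\end{equation}
For $|b|\le q/2$ and $\sigma\in\R$, set
\begin{equation*}
\phi(b,x)=\log\big(1+bg(x)/\rho\big),\qquad\psi(\sigma,x)=\rho\theta\chi(x)+\sigma\big(1-\theta+\theta\kappa(x)\big).
\end{equation*}
Then $|\phi|\le2|b|/q$, and $\phi$ is $2/q$-Lipschitz in $b$ and $1$-Lipschitz in $x$. By \eqref{explicit} and \eqref{moments}, if the active player receives $\phi(b,X)$ and the passive player receives $\psi(\sigma,X)$, their initial values are
\begin{equation}\label{transfer}
0\quad\text{and}\quad\sigma+\theta b,
\end{equation}
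respectively.

Cut $w$ into three pieces of equal length. Let $x_1$, $x_2$, $x_3$ be, in this order, the terminal values of the first coordinate of $w^{(1)}$, the second coordinate of $w^{(2)}$ and the first coordinate of $w^{(3)}$. Each is linear in $w$ with norm at most $4$. Put
\begin{equation*}
b_1=\phi(v^2,x_1),\qquad b_2=\phi(v^1+b_1,x_2),\qquad b_3=\phi(b_2,x_3).
\end{equation*}
These are well defined. Indeed, with $\nu=\min\{1,q\}$ we have $|v|\le q\nu^2/12$, hence $|v^1+b_1|\le3|v|/\nu\le q\nu/4$, then $|b_2|\le\nu/2$, and finally $|b_3|\le1$. Define
\begin{align*}
&S=\big(\psi(s^1,x_2),\ \psi(0,x_1)+\psi(s^2,x_3)\big),\qquad U=(b_3,0),\\
&\lambda=\max\{\lambda_0(x_2),\lambda_0(x_3)\}.
\end{align*}
Consider the sequence
\begin{align*}
\Phi_0&=(s^1+v^1,\ s^2+v^2),\\
\Phi_1&=(s^1+v^1+b_1,\ s^2+\psi(0,x_1)),\\
\Phi_2&=(\psi(s^1,x_2),\ s^2+\psi(0,x_1)+b_2),\\
\Phi_3&=S+U.
\end{align*}
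Suppose that $\theta=1$ or $v=0$, so that $\theta b=b$ at each use of \eqref{transfer}. Then this sequence satisfies the hypothesis of Lemma \ref{compose}, with active players $1$, $2$, $1$. This proves (a).

If $\lambda>0$, then $g(x_2)=0$ or $g(x_3)=0$, and in either case $b_3=0$. For $q\ge8$, the Lipschitz constant of $b_3$ in $v$ is at most $(2/q)^2(1+2/q)\le1/q$. Its Lipschitz constant in $w$ is at most $4(1+\frac14+\frac1{16})\le6$. This proves (b). If $\lambda<1$, then $\kappa(x_2)=\kappa(x_3)=0$. Properties (c) and (d) now follow from the formulas for $S$ and $\lambda$.
\end{proof}

We next describe terminal functionals that almost forget the initial value. Let
\begin{equation*}
D=\{(y,\ell)\in\R^2\times[0,2]:\ |y|\le1,\text{ and }y=0\text{ or }\ell=0\}.
\end{equation*}
The parameter $\ell$ allows us to switch the construction off when there is no signal.
\begin{definition}
Let $R,N\ge1$ and $L\ge0$. An \emph{$(R,L,N)$-eraser} is a map $G:D\times\Omega\to\R^2$ such that
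\begin{itemize}
\item[(E1)] $\cE[G(y,\ell,\cdot)]=y$;
\item[(E2)] $|G|\le R$, and $G(0,\ell,\cdot)=0$ for $\ell\ge1$;
\item[(E3)] $|G(y,\ell,w)-G(\bar y,\bar\ell,\bar w)|\le N^{-1}|y-\bar y|+L(|\ell-\bar\ell|+\|w-\bar w\|)$.
\end{itemize}
\end{definition}
For example, $G(y,\ell,w)=y$ is a $(1,0,1)$-eraser. An eraser remains one when $R$ or $L$ is increased or $N$ is decreased. The key step is to chain erasers so that each one removes the steepness created by its predecessor. The range of the chain must not depend on its length.
\begin{lemma}\label{chain}
There is an absolute constant $c_0\ge1$ with the following property. Let $G_i$ be an $(R,L_i,N_i)$-eraser for $i=1,\ldots,k$, and suppose that $L_{i-1}+1\le N_i$ for $2\le i\le k$. Then there is a
\begin{equation*}
\big(c_0R,\ c_04^k(R+L_k),\ 64^kN_1\big)\text{-eraser}.
\end{equation*}
\end{lemma}
\begin{proof}
Use Lemma \ref{lever} with $\Lambda=0$ and $q=64R$. Then $\rho\le cR$, and $U$ is defined for $|v|\le R$. Cut $w$ into $2k$ pieces of equal length. Given $(y,\ell)\in D$, start from $s_0=0$, $y_0=y$, $\ell_0=\min\{2\ell,2\}$. For $i=1,\ldots,k$, put
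\begin{equation}\label{round}
\begin{aligned}
&v_i=G_i(y_{i-1},\ell_{i-1},w^{(2i-1)}),&&\theta_i=\min\{1,2-\ell_{i-1}\},\\
&s_i=S(s_{i-1},\theta_i,w^{(2i)}),&&y_i=U(v_i,w^{(2i)}),\\
&\ell_i=2\max\{\ell_{i-1}-1,\lambda(w^{(2i)})\}.
\end{aligned}
\end{equation}
We show that $G(y,\ell,w)=s_k+y_k$ is the required eraser.

\emph{Step 1.} Suppose that $(y_{i-1},\ell_{i-1})\in D$. If $v_i\ne0$, then $\ell_{i-1}<1$ by (E2), so $\theta_i=1$. If $y_i\ne0$, then $v_i\ne0$ and $\lambda(w^{(2i)})=0$, so $\ell_i=0$. Hence $(y_i,\ell_i)\in D$, and the recursion is well defined. By (E1) for $G_i$ and Lemma \ref{lever}(a), the sequence
\begin{equation*}
y,\quad s_0+v_1,\quad s_1+y_1,\quad s_1+v_2,\quad\ldots,\quad s_k+y_k
\end{equation*}
satisfies the identities in Lemma \ref{compose}. The next two steps show that its terms are bounded and Lipschitz. This gives (E1) for $G$.

\emph{Step 2.} The value $\ell_i=2$ is absorbing, and it is reached as soon as $\lambda(w^{(2i)})=1$. Until it is reached, Lemma \ref{lever}(c) gives $|s_i|\le3\rho$ by induction. In the round in which it is reached, $|s_i|\le12\rho$. After that round $\theta_i=0$, so $s_i$ is constant and $y_i=0$. Thus $|G|\le12\rho+1\le cR$. If $\ell\ge1$, then $\ell_0=2$ and $G=0$. This proves (E2).

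\emph{Step 3.} Let $\Delta$ denote the difference between the quantities belonging to $(y,\ell,w)$ and $(\bar y,\bar\ell,\bar w)$, and put $\eta=|\ell-\bar\ell|+\|w-\bar w\|$. Corresponding pieces differ by at most $3k\eta$. From \eqref{round} and Lemma \ref{lever} we obtain
\begin{equation*}
|\Delta\ell_i|\le12k2^i\eta,\qquad|\Delta s_i|\le3|\Delta s_{i-1}|+cRk2^i\eta.
\end{equation*}
Consequently $|\Delta s_k|\le cRk3^k\eta\le cR4^k\eta$. By (E3) for $G_i$ and Lemma \ref{lever}(b),
\begin{equation*}
|\Delta y_i|\le\frac{|\Delta y_{i-1}|}{64N_i}+B(L_i+1)\eta,\qquad B=c4^k.
\end{equation*}
Since $L_{i-1}+1\le N_i$, induction gives
\begin{equation*}
|\Delta y_i|\le\frac{|y-\bar y|}{64^iN_1}+2B(L_i+1)\eta.
\end{equation*}
Taking $i=k$ proves (E3).
\end{proof}

Each use of Lemma \ref{chain} climbs one level of the hierarchy.
\begin{lemma}\label{levels}
There are constants $1\le K_j\le c^{2^j}$ such that, for all integers $j\ge0$ and $k\ge1$, there is a
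\begin{equation*}
\big(K_j,\ K_j4^k,\ 4^{A_j(k)+k}\big)\text{-eraser}.
\end{equation*}
\end{lemma}
\begin{proof}
For $j=0$, chain $k$ copies of the $(1,0,1)$-eraser. This works with $K_0=c_0$, since $64^k=4^{A_0(k)+k}$.

Assume the assertion for $j$. Choose an integer $m_*\ge1$ with $2K_j\le4^{m_*}\le8K_j$. Put $m_k=m_*$ and $m_{i-1}=A_j(m_i)$ for $i=k,\ldots,2$. Let $G_i$ be an eraser with parameters
\begin{equation*}
R=K_j,\qquad L_i=K_j4^{m_i},\qquad N_i=4^{A_j(m_i)+m_i}.
\end{equation*}
As $m_i\ge m_*$, we have $L_{i-1}+1\le2K_j4^{A_j(m_i)}\le N_i$. Moreover,
\begin{equation*}
A_j(m_1)=A_j^{(k)}(m_*)\ge A_{j+1}(k).
\end{equation*}
Lemma \ref{chain} now gives the assertion for $j+1$ with $K_{j+1}=9c_0K_j^2$. Hence $9c_0K_j=(9c_0^2)^{2^j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $G$ be an $(R,L,N)$-eraser. The functionals $F^\pm=G(\pm e_1,0,\cdot)$ are $L$-Lipschitz and bounded by $R$. They differ by at most $2/N$, and $\cE[F^\pm]=\pm e_1$.

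Next, cut $w$ into two halves and put
\begin{equation}\label{steep}
F(w)=G\big(\chi(Nw^1(1/2))e_1,\,0,\,w^{(2)}\big),
\end{equation}
where $w^1$ is the first coordinate of $w$ and $\chi$ is as in Lemma \ref{lever}. By (E3), $F$ is $(1+3L)$-Lipschitz. By Lemma \ref{compose}, $Y_{1/2}=\chi(NW^1_{1/2})e_1$. Formula \eqref{explicit} gives, for $t<1/2$,
\begin{equation*}
Z^{11}_t=N\,\frac{E_t\big[\chi'(NW^1_{1/2})\exp\chi(NW^1_{1/2})\big]}{E_t\big[\exp\chi(NW^1_{1/2})\big]}.
\end{equation*}
On the event $\{|W^1_{1/2}|<1/N\}$ this tends to $N$ as $t\uparrow1/2$. Hence $\|Z^{11}\|_\infty\ge N$.

Given $j$ and a large $m$, let $k$ be the largest integer with $1+3K_{j+1}4^k\le m$. Then $m\le5^k$, and \eqref{ack1} gives $A_{j+1}(k)\ge2A_j(m)$. The eraser of Lemma \ref{levels} for $j+1$ and $k$ proves both assertions, with $r=K_{j+1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Use \eqref{steep} with the eraser of Lemma \ref{levels} for $j=k$. The supremum and the Lipschitz constant of $F$ are at most $1+3K_k4^k\le c^{2^k}$, while $\|Z^{11}\|_\infty\ge A(k)$. This is the lower bound in \eqref{main}.

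For the upper bound, we have $n=2$ and $R=\sqrt2\,m$, and $C$ is an absolute constant. The induction in Lemma \ref{lyap} has two steps. The first gives a function and a constant bounded by $\exp(cm^2)$ on the ball of radius $2R$. The second gives a function $h$ whose derivatives up to order two are bounded there by $\exp\exp(cm^2)$. The constant $K$ in Lemma \ref{energy} is polynomial in this bound, and so are $J$ and $1/\epsilon$ in \eqref{choice}. Thus $j\le\exp\exp(cm^2)$ in Theorem \ref{upper}, and $\mathcal{Z}(m)\le A_j(\max\{j,m\})$ gives the upper bound. The last assertion follows from Theorem \ref{lower}(i).
\end{proof}

For non-uniqueness we chain infinitely many erasers. After each one, the remaining dependence on the initial value is so small that it can be moved onto an extremely rare event.

\begin{proof}[Proof of Theorem \ref{nonunique}]
We proceed in three steps.

\emph{Step 1.} Put $K=K_{j+1}$ and $\Lambda_k=A_{j+1}(k)$ for $k\ge1$. By Lemma \ref{levels}, there is a $(K,K4^{k+3},N_k)$-eraser $G_k$ with $N_k=4^{A_{j+1}(k+3)}$. Let $p_k,\lambda_k,S_k,U_k$ be given by Lemma \ref{lever} for $\Lambda=\Lambda_k$ and $\rho=1$. Since $\Lambda_k\ge2$,
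\begin{equation*}
A_{j+1}(k+3)\ge A_1^{(3)}(\Lambda_k)\ge30\Lambda_k^2\ge3(\Lambda_k+4)^2+3.
\end{equation*}
Hence $1/N_k\le p_k^3/12$, and $U_k$ is defined for $|v|\le1/N_k$.

Cut $w$ at the times $t_i=1-2^{-i}$. For $|y|\le1$, start from $s_0=0$, $y_0=y$, $\ell_0=0$, and put
\begin{align*}
&\bar v_k=G_k(0,\ell_{k-1},w^{(2k-1)}),&&v_k=G_k(y_{k-1},\ell_{k-1},w^{(2k-1)})-\bar v_k,\\
&s_k=S_k(s_{k-1}+\bar v_k,\theta_k,w^{(2k)}),&&y_k=U_k(v_k,w^{(2k)}),\\
&\theta_k=\min\{1,2-\ell_{k-1}\},&&\ell_k=2\max\{\ell_{k-1}-1,\lambda_k(w^{(2k)})\}.
\end{align*}
By (E3), $|v_k|\le1/N_k$. If $v_k\ne0$, then $y_{k-1}\ne0$, so $\ell_{k-1}=0$ and $\theta_k=1$. As in Lemma \ref{chain}, $(y_k,\ell_k)\in D$ for all $k$, and the sequence
\begin{equation}\label{sequence}
y,\quad s_0+\bar v_1+v_1,\quad s_1+y_1,\quad s_1+\bar v_2+v_2,\quad s_2+y_2,\quad\ldots
\end{equation}
satisfies the identities in Lemma \ref{compose}. Observe that $s_k$ and $\ell_k$ do not depend on $y$.

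We have $|\bar v_k|\le K$, and $\bar v_k=0$ unless $\theta_k=1$. Lemma \ref{lever}(c) therefore gives $|s_k|\le3$ while $\ell_k<2$, and $|s_k|\le3K+12$ in the round in which $\ell_k$ reaches $2$. From that round on, $y_k=0$ and $s_k$ is constant. In particular, the terms of \eqref{sequence} are uniformly bounded. Each is Lipschitz, being a composition of Lipschitz maps.

\emph{Step 2.} We have $\|w^{(2k)}\|\le2^{k+1}\|w\|$. By Lemma \ref{lever}(d), $\ell_k=2$ on the ball
\begin{equation*}
\mathcal{B}_k=\{\|w\|\le2^{-k-3}A_{j+1}(k)\}.
\end{equation*}
These balls exhaust $\Omega$. So $F=\lim_ks_k$ exists for every path, is bounded, does not depend on $y$, and equals $s_k$ on $\mathcal{B}_k$.

For two paths at distance $\eta$, the recursion gives
\begin{equation*}
|\Delta\ell_k|\le2^{k+4}\eta,\qquad|\Delta\bar v_k|\le cK8^k\eta,\qquad|\Delta s_k|\le3|\Delta s_{k-1}|+cK8^k\eta.
\end{equation*}
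Thus $F$ is $c_1K8^k$-Lipschitz on $\mathcal{B}_k$, for an absolute constant $c_1$. Given a large $m$, let $k$ be the largest integer with $c_1K8^k\le m$. Then $m\le9^k$, and \eqref{ack1} gives $A_{j+1}(k)\ge2^{k+3}A_j(m)$. This proves (i).

\emph{Step 3.} Let $(Y^k,Z^k)$ be the solution with terminal functional $s_k+y_k$. By Lemma \ref{compose} and uniqueness, $Y^k_0=y$, and for $k'\ge k$ the solutions $(Y^{k'},Z^{k'})$ and $(Y^k,Z^k)$ agree on $[0,t_{2k}]$. The event $\{\ell_k=2\}$ belongs to $\mathcal{F}_{t_{2k}}$, and on it both terminal values equal $s_k=F$. On this event both solutions therefore equal $(F,0)$ after $t_{2k}$.

The events $\{\ell_k=2\}$ increase to $\Omega$. Hence the sequence $(Y^k,Z^k)$ is almost surely eventually constant, and its limit $(Y,Z)$ solves \eqref{bsde} with terminal value $F(W)$ and $Y_0=y$. By (A3), $Y$ is bounded. By Lemma \ref{energy}(i), $Z\cdot W\in BMO$. This proves (ii).
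\end{proof}

\begin{remark}
The functional \eqref{steep} depends on finitely many values of $W$, yet $Y_{1/2}$ changes by $1$ when $W^1_{1/2}$ moves by $1/N$. This rules out every estimate $|u(t,w)-u(t,\bar w)|\le H\|w-\bar w\|^\beta$ in which $H$ and $1/\beta$ are bounded by primitive recursive functions of $\sup|F|$ and $\Lip F$. We have not determined the exact level that belongs to a given bound $|F|\le r$. For \eqref{game} and large $r$, our proofs place it between $\log_2\log_2r-c$ and $\exp\exp(cr^2)$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BF} A. Bensoussan and J. Frehse. Smooth solutions of systems of quasilinear parabolic equations. \emph{ESAIM Control Optim. Calc. Var.} \textbf{8}, (2002), 169--193.
\bibitem{Bo} V. I. Bogachev. Gaussian Measures. \emph{American Mathematical Society}, Providence, 1998.
\bibitem{BE} P. Briand and R. Elie. A simple constructive approach to quadratic BSDEs with or without delay. \emph{Stochastic Process. Appl.} \textbf{123}, (2013), 2921--2939.
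\bibitem{CN} P. Cheridito and K. Nam. Multidimensional quadratic and subquadratic BSDEs with special structure. \emph{Stochastics} \textbf{87}, (2015), 871--884.
\bibitem{FHT} S. Fan, Y. Hu and S. Tang. Multi-dimensional non-Markovian backward stochastic differential equations of interactively quadratic generators. arXiv:2410.08748.
\bibitem{FHT1} S. Fan, Y. Hu and S. Tang. Systems of quadratic BSDEs with unbounded terminal data. arXiv:2611.29271.
\bibitem{FR} C. Frei and G. dos Reis. A financial market with interacting investors: does an equilibrium exist? \emph{Math. Financ. Econ.} \textbf{4}, (2011), 161--182.
\bibitem{G} W. T. Gowers. Lower bounds of tower type for Szemer\'{e}di's uniformity lemma. \emph{Geom. Funct. Anal.} \textbf{7}, (1997), 322--337.
\bibitem{GRS} R. L. Graham, B. L. Rothschild and J. H. Spencer. Ramsey Theory. Second edition. \emph{Wiley}, New York, 1990.
\bibitem{HR} J. Harter and A. Richou. A stability approach for solving multidimensional quadratic BSDEs. \emph{Electron. J. Probab.} \textbf{24(4)}, (2019), 1--51.
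\bibitem{HT} Y. Hu and S. Tang. Multi-dimensional backward stochastic differential equations of diagonally quadratic generators. \emph{Stochastic Process. Appl.} \textbf{126}, (2016), 1066--1086.
\bibitem{J} J. Jackson. The reverse H\"{o}lder inequality for matrix-valued stochastic exponentials and applications to quadratic BSDE systems. \emph{Stochastic Process. Appl.} \textbf{160}, (2023). arXiv:2202.13886.
\bibitem{JZ} J. Jackson and G. \v{Z}itkovi\'{c}. Existence and uniqueness for non-Markovian triangular quadratic BSDEs. \emph{SIAM J. Control Optim.} \textbf{60}, (2022). arXiv:2101.12302.
\bibitem{Ko} M. Kobylanski. Backward stochastic differential equations and partial differential equations with quadratic growth. \emph{Ann. Probab.} \textbf{28}, (2000), 558--602.
\bibitem{L} P. Luo. A type of globally solvable BSDEs with triangularly quadratic generators. \emph{Electron. J. Probab.} \textbf{25}, (2020). arXiv:1904.11531.
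\bibitem{N} K. Nam. Global well-posedness of non-Markovian multidimensional superquadratic BSDE. arXiv:1912.03692.
\bibitem{PP} E. Pardoux and S. Peng. Adapted solution of a backward stochastic differential equation. \emph{Systems Control Lett.} \textbf{14}, (1990), 55--61.
\bibitem{P} S. Peng. Open problems on backward stochastic differential equations. In Control of Distributed Parameter and Stochastic Systems. \emph{Kluwer}, Boston, 1999, 265--273.
\bibitem{Ta} T. Tao. Szemer\'{e}di's regularity lemma revisited. \emph{Contrib. Discrete Math.} \textbf{1}, (2006), 8--28.
\bibitem{T} R. Tevzadze. Solvability of backward stochastic differential equations with quadratic growth. \emph{Stochastic Process. Appl.} \textbf{118}, (2008), 503--515.
\bibitem{Wa} S. Wang. Universal existence and generic uniqueness for quadratic BSDE systems in a two-player stochastic differential game. arXiv:2609.29762.
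\bibitem{XZ} H. Xing and G. \v{Z}itkovi\'{c}. A class of globally solvable Markovian quadratic BSDE systems and applications. \emph{Ann. Probab.} \textbf{46}, (2018), 491--550.
\bibitem{Z} J. Zhang. Backward Stochastic Differential Equations: From Linear to Fully Nonlinear Theory. \emph{Springer}, New York, 2017.
\end{thebibliography}
\end{document}
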